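\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\Nm}{\mathrm N}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\lo}{\lessapprox}
\newcommand{\sums}{\sideset{}{^*}\sum}
\renewcommand{\pmod}[1]{\,(\mathrm{mod}\,#1)}

\title{Sums of two norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D57, 11D85, 11N36, 11N75}

\begin{document}
\begin{abstract}
We prove that, given any two cubic fields, every large integer satisfying the local conditions is a sum of two positive norms of algebraic integers, one from each field. If one of the fields is cyclic, then the other may be a number field of any degree. For the second statement we show that suitable products of primes up to $x$ have exponent of distribution $5/8$, uniformly for residues as large as $x$. This is reduced to a determinant equation, for which Selberg's spectral gap suffices.
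\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ and $L$ be number fields with norms $\Nm_K$ and $\Nm_L$ down to $\Q$. The equation
\begin{equation}\label{eq:main}
\Nm_K(\xi)+\Nm_L(\eta)=n,\qquad \xi\in\OO_K,\quad \eta\in\OO_L,
\end{equation}
is the basic binary additive problem for norm forms. For $K=L=\Q(i)$ it is solved by Lagrange's theorem. As long as one field is quadratic, its ideals are counted by a divisor sum of length $\sqrt n$, which is accessible to Linnik's dispersion method \cite{Linnik,ABL}. For two cubic fields the count is instead an analogue of the unsolved problem of evaluating $\sum_{a<n}\tau_3(a)\tau_3(n-a)$.

In higher degree the known methods need more variables. Birch, Davenport, and Lewis \cite{BDL} applied the circle method after adding a $d$-th power to two norm forms of degree $d$. The results on rational points in \cite{HBS,BM} likewise have an extra variable. For fixed $n$ and normal $K=L$, Nowak \cite{Nowak} gave upper bounds for the number of pairs of norms with difference $n$. Matching lower bounds for $\Q(i)$ are due to Hooley and Indlekofer (see the references there).

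In this paper we solve \eqref{eq:main} for all pairs of cubic fields, and for all pairs that include a cyclic cubic field. We call the elements of $\Nm_K(\OO_K)$ the \emph{$K$-norms}.

\begin{definition}[Admissible integer]
Let $\mathcal N_{K,p}:=\Nm_K(\OO_K\otimes\Z_p)\subseteq\Z_p$. An integer $n$ is \emph{admissible} if $n\in\mathcal N_{K,p}+\mathcal N_{L,p}$ for every prime $p$.
\end{definition}

This is clearly necessary for \eqref{eq:main}. The following is obtained from Theorems \ref{thm:cyclic} and \ref{thm:nongalois} by taking $x=n$ and $x\to\infty$, after exchanging the fields if necessary.

\begin{theorem}\label{thm:main}
Let $K$ be a number field and let $L$ be a cubic field. Suppose that $K$ is cubic or that $L$ is cyclic.
\begin{enumerate}
\item[(a)] Every sufficiently large admissible $n$ is the sum of a positive $K$-norm and a positive $L$-norm. There are at least $n(\log n)^{-O_{K,L}(1)}$ such pairs of norms.
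\item[(b)] Equation \eqref{eq:main} satisfies the integral Hasse principle. For every admissible $n\neq0$ it has solutions with infinitely many different values of $\Nm_K(\xi)$.
\end{enumerate}
\end{theorem}

As far as we know, part (a) was not previously available for any pair of fields of degree at least three. The result is unconditional and makes no assumption on the class numbers. It is ineffective because of Siegel's theorem. After multiplication by units, the conjugates of $\xi$ and $\eta$ in part (a) are $O(n^{1/[K:\Q]})$ and $O(n^{1/3})$.

\subsection{Examples}
If $p$ is unramified in $L$, then $\mathcal N_{L,p}$ contains all units. One of $n$ and $n-1$ is a unit, so there is no condition at $p$. Hence only primes ramified in both fields matter. For $\Q(\sqrt[3]2)$ the local norms at $2$ and $3$ are surjective. For $\Q(\cos\frac{2\pi}7)$ the non-zero local norms at $7$ are the numbers $7^ju$ with $u\equiv\pm1\pmod 7$. This gives the following.

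\begin{corollary}
Let $n$ be sufficiently large. Then $n$ is a sum of two positive values of $X^3+2Y^3+4Z^3-6XYZ$ at integer points. It is a sum of two positive $\Q(\cos\frac{2\pi}7)$-norms if and only if $n\not\equiv\pm3\pmod7$.
\end{corollary}

\subsection{An equidistribution theorem}
When $K$ is arbitrary, we sieve the inert primes of $L$ out of the numbers $n-a$, where $a$ runs over a convenient set of $K$-norms. The sieve has dimension $2/3$, and it needs an exponent of distribution of at least $0.6122$ in the residue class $n$.

For smooth numbers in a fixed class, Drappeau \cite{Drappeau} obtained the exponent $3/5$ and Pascadi \cite{Pascadi} obtained $5/8$. For a residue of size $x$, the approach of Assing, Blomer, and Li \cite{ABL} loses a power that depends on progress towards the Ramanujan--Petersson conjecture. It leads to $153/256=0.5976\ldots$ in the work of Lichtman \cite{Lichtman} on primes with triply well-factorable weights, and in the work of Jain \cite{Jain} on smooth numbers. (Jain also mentions a draft with a further improvement, which we have not seen.) The exponent $153/256$ is too small for our purpose, so we remove the loss.

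\begin{definition}[Siegel--Walfisz condition]
A sequence $\beta$ supported on $r\asymp R$ is \emph{Siegel--Walfisz away from $W$} if, for every $A>0$, we have $\sum_r\beta(r)\chi(r)\ll_AR(\log x)^{-A}$ for all non-principal $\chi$ whose modulus is at most $(\log x)^A$ and coprime to $W$.
\end{definition}

\begin{theorem}\label{thm:level}
For every $\eps>0$ there are $\sigma_1,\dots,\sigma_t>0$ with sum $1$ for which the following holds. Fix $A,B\geq1$ and positive integers $a_0\mid W$, and let $1\leq|n|\leq Bx$. Let $\alpha_i$ be a bounded sequence, supported on primes $p\in(x^{\sigma_i},2x^{\sigma_i}]$ with $p\nmid n$, which is Siegel--Walfisz away from $W$. Then for $\alpha=\alpha_1\ast\cdots\ast\alpha_t$ we have, uniformly in $n$,
\[
\sum_{\substack{q\leq x^{5/8-\eps}\\(q,nW)=1}}\bigg|\sum_{a_0a\equiv n\pmod q}\alpha(a)-\frac1{\varphi(q)}\sum_a\alpha(a)\bigg|\ll\frac x{(\log x)^A}.
\]
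\end{theorem}

\subsection{Sketch of the proof of Theorem \ref{thm:level}}
For moduli $q\approx Q$, factorise $a=mr$ with $r$ slightly larger than $Q$. Cauchy--Schwarz in $q$ and $m$ leads to $mr_1-qk=n$ and $r_2=r_1+fq$ with $f$ very small. Eliminating $q$ and $m$ gives
\[
r_2k\equiv-fn\pmod{r_1}.
\]
This is the original problem, except that the weighted variable $m$ has become a smooth variable $k$.

At this point it is usual to pass to exponential sums. We instead repeat the same step. Write $r_2=cu$ with $u$ of size $U\approx Q^2/x$, put $d=r_1$ and $v=uk$, and apply Cauchy--Schwarz in $d$ and $c$. We arrive at
\[
cv-dk=h,\qquad u_1\mid v,\qquad u_2\mid v+jd,
\]
with $j$ small and with smooth weights on all of $c,d,k,v$.

For each $u_1,u_2$ we expect about $x/U^2$ solutions. In the spectral expansion at level $U^2$, Cauchy--Schwarz separates the $h$-th Fourier coefficient from everything else. Its mean square is then controlled by Weil's bound, so no bound for an individual Hecke eigenvalue is needed. The error is about $x^{1/2}+x^{3/4}/U$. Both terms are acceptable precisely when $U<x^{1/4}$, that is, when $Q<x^{5/8}$.

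The first Cauchy--Schwarz is as in \cite{Drappeau}. The technique of keeping a determinant equation intact, so that its symmetries are not hidden by an early Poisson summation, is due to Grimmelt and Merikoski \cite{GM}. The treatment of the $h$-th coefficient follows Topacogullari \cite{Top}.

\subsection{Further discussion}
The $\beta$-sieve has been used to detect norms by Irving \cite{Irving} and Shute \cite{Shute}, in problems on rational points. For two non-Galois cubic fields we use instead an inequality of vector sieve type (cf.\ Br\"udern and Fouvry \cite{BF}), for which the exponent $1/2$ is enough.

Recent preprints of OpenAI \cite{OAI1,OAI2} treat correlations of multiplicative functions and smooth shifted primes, for fixed shifts. We do not use them. Part (a) has a difficulty that a fixed shift does not have: if $a+b=n$ and $\chi$ is an odd character modulo $n$, then $\chi(a)=-\chi(b)$. Any proof therefore has to control, at least implicitly, characters whose conductor is as large as the summands.

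We do not obtain an asymptotic formula. We also leave open the case where $L$ is non-Galois and $[K:\Q]\geq4$, and the case where both degrees exceed three.

\section{Background}

\subsection{Weights}
Throughout, $x$ is large and $2\leq Y\leq x$. We write $A\lo B$ for $A\ll Y^{O(1)}x^{o(1)}B$, where the exponent of $Y$ is \emph{absolute}. An integer is \emph{$z$-rough} if all its prime factors exceed $z$. For $1\leq|d|\leq x^{O(1)}$ we have
\begin{equation}\label{eq:rough}
\#\{r\leq R: r\text{ is $z$-rough},\ (r,d)>1\}\ll (R/z)\log x.
\end{equation}

A \emph{$Y$-weight} is a smooth function supported on $[Y^{-1},Y]^m$ whose derivatives of order $i$ are $O_i(Y^i)$. By Mellin inversion, a $Y$-weight is an integral, of total mass $Y^{O(1)}$, of functions $y_1^{it_1}\cdots y_{m-1}^{it_{m-1}}\psi(y_m)$ with $\psi$ a $Y$-weight. We call this \emph{separating variables}.

\subsection{Sums of Kloosterman sums}
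\begin{lemma}\label{le:kloo}
Let $q=rs$ with $(r,s)=1$, and let $h\neq0$ be coprime to $q$. Let $b(\ell)\lo1$ be supported on $\ell\asymp N$, and let $\phi$ be a $Y$-weight. Put $X=C_0^2r/N$. If $|h|\leq YX$ and $q,N,C_0\leq x^{O(1)}$, then
\[
\sum_\ell b(\ell)\sum_{\substack{s\mid c\\(c,r)=1}}\frac{S(h\bar r,\pm\ell;c)}c\,\phi\Big(\frac c{C_0}\Big)\lo(rN)^{1/2}\Big(1+\frac Nq\Big)^{1/2}\Big(1+\frac{\sqrt X}q\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume $h>0$. By separating variables we replace $\phi(c/C_0)$ by a $Y^{O(1)}$-weight in $Z^{-1}\sqrt{h\ell}/(c\sqrt r)$, where $Z=\sqrt{h/X}\leq Y$.

Up to a unimodular factor depending on $\ell$, the Kloosterman sum is that of $\Gamma_0(q)$ for the cusps $\infty,1/s$ and the modulus $c\sqrt r$ \cite[(1.6)]{DI}. Kuznetsov's formula \cite[Theorem 1]{DI} thus gives
\[
\sqrt r\sum_f\widetilde\phi(t_f)\overline{\rho_{f,\infty}(h)}\sum_\ell b'(\ell)\rho_{f,1/s}(\pm\ell),\qquad |b'|=|b|.
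\]
Here $f$ runs over the Maass, holomorphic, and continuous spectrum, with the usual normalising factors absorbed into $\rho$. By \cite[Lemma 7.1]{DI} we have $\widetilde\phi(t_f)\lo(1+|t_f|)^{-5/2}$, unless $t_f=i\theta_f$ is exceptional. In that case $\widetilde\phi(t_f)\lo1+Z^{-2\theta_f}$, and $\theta_f\leq1/4$ by Selberg's theorem.

For $T\geq1$ and $\Xi\geq\max(1,q/\sqrt h)$ we have, up to factors $(xT\Xi)^{o(1)}$,
\begin{align}
\sum_{|t_f|\leq T}\Big|\sum_\ell b'(\ell)\rho_{f,1/s}(\pm\ell)\Big|^2&\ll\Big(T^2+\frac Nq\Big)\|b\|_2^2,\label{eq:ls}\\
\sum_{|t_f|\leq T}|\rho_{f,\infty}(h)|^2&\ll T^2+\frac{\sqrt h}q,\label{eq:single}\\
\sum_{f\ \mathrm{exceptional}}\Xi^{4\theta_f}|\rho_{f,\infty}(h)|^2&\ll\frac{\Xi\sqrt h}q\Big(1+\frac{\sqrt h}q\Big).\label{eq:exc}
\end{align}
The first bound is \cite[Theorem 2]{DI}, and the other two are in \cite[Section 4.1]{Top}. Cauchy--Schwarz with \eqref{eq:ls} and \eqref{eq:single}, in dyadic ranges of $T$, handles everything apart from the factor $Z^{-2\theta_f}$. It remains to show that
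\[
\sum_{f\ \mathrm{exceptional}}Z^{-4\theta_f}|\rho_{f,\infty}(h)|^2\lo1+\sqrt X/q.
\]
If $\sqrt h\geq q$, this follows from \eqref{eq:single} and $Z^{-4\theta_f}\leq1+Z^{-1}$. Otherwise it follows from \eqref{eq:exc} with $\Xi=\max(Z^{-1},q/\sqrt h)$.
\end{proof}

\subsection{Consequences of the large sieve}
\begin{lemma}\label{le:bv}
Fix $\delta,A>0$ and $W$. Let $M,R\gg x^\delta$ with $MR\ll x$. Let $\alpha,\beta$ be bounded and supported on $m\asymp M$ and $r\asymp R$. Suppose that $\beta$ is supported on $x^\delta$-rough integers and is Siegel--Walfisz away from $W$. Then
\begin{align}
\sum_{\substack{q\leq x^{1/2-\delta}\\(q,W)=1}}\max_{(b,q)=1}\bigg|\sum_{mr\equiv b\pmod q}\alpha(m)\beta(r)-\frac1{\varphi(q)}\sum_{(mr,q)=1}\alpha(m)\beta(r)\bigg|&\ll\frac x{(\log x)^A},\label{eq:bv}\\
\sum_{\substack{q\ll Rx^{-\delta}\\(q,W)=1}}\ \sums_{b\pmod q}\bigg|\sum_{r\equiv b\pmod q}\beta(r)-\frac1{\varphi(q)}\sum_r\beta(r)\bigg|^2&\ll\frac{R^2}{(\log x)^A}.\label{eq:bdh}
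\end{align}
\end{lemma}

This is \cite[Theorem 0]{BFI}. Its proof expands in characters, using the large sieve for large conductors and the Siegel--Walfisz condition for small ones. Only conductors dividing $q$ occur, and these are coprime to $W$. The condition $(r,q)=1$ may be inserted or removed by \eqref{eq:rough}.

\subsection{The sieve of dimension $2/3$}
\begin{lemma}\label{le:sieve}
Let $\mathcal A$ be a finite multiset of integers, and let $\mathcal A_d$ count its multiples of $d$. Let $\mathcal P$ be a set of odd primes such that, for $2\leq w<w'$,
\[
\prod_{p\in\mathcal P,\ w\leq p<w'}\Big(1-\frac1{p-1}\Big)^{-1}\leq\Big(\frac{\log w'}{\log w}\Big)^{2/3}\Big(1+O\Big(\frac1{\log w}\Big)\Big).
\]
Let $P(y)$ be the product of the $p\in\mathcal P$ with $p<y$. There is $c>0$ such that for $X>0$ and large $y$,
\[
\#\{m\in\mathcal A:(m,P(y))=1\}\geq\frac{cX}{(\log y)^{2/3}}-\sum_{d\mid P(y),\ d\leq y^{1.23}}\Big|\mathcal A_d-\frac X{\varphi(d)}\Big|.
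\]
\end{lemma}

This follows from the Rosser--Iwaniec sieve \cite[Theorem 11.13]{FI}, whose sifting limit in dimension $2/3$ is $1.2242\ldots<1.23$ \cite[Section 11.19]{FI}.

\section{A determinant equation}
In this section and the next we let $x^{1/2}\leq R\leq x^{3/4}$ and $1\leq U\leq x^{1/4}$. We put
\begin{equation}\label{eq:param}
M=x/R,\qquad C=R/U,\qquad V=UM,\qquad J=V/R,
\end{equation}
so that $CV=x$ and $V^2=xUJ$. We assume that $J\geq1$ and $1\leq|h|\leq Yx$.

\begin{proposition}\label{prop:det}
Let $\Phi$ be a $Y$-weight, let $j\neq0$, and let $1\leq u_1,u_2\ll U$ be coprime to $hj$. Define
\[
\mathcal S(u_1,u_2):=\sum_{\substack{c,d,v\\cv\equiv h\pmod d\\u_1\mid v,\ u_2\mid v+jd}}\Phi\Big(\frac cC,\frac dR,\frac vV\Big).
\]
There is a function $\mathcal M(v)\lo C$, supported on $v\leq YV$ and depending only on $\Phi$ and $h$, such that
\[
\mathcal S(u_1,u_2)-\frac1{u_2}\sum_{\substack{u_1\mid v\\(v,u_2)=1}}\mathcal M(v)\lo\frac{x^{1/4}V}{u_1\sqrt{u_2}}.
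\]
\end{proposition}

The proof uses the following form of the Selberg--Kuznetsov identity.

\begin{lemma}\label{le:selberg}
We have
\[
\mathcal T(a,b;v):=\sum_{\substack{d,k\pmod v\\dk\equiv-h}}e\Big(\frac{ad+bk}v\Big)=\sum_{l\mid(a,b,v)}l\,S\Big(h,-\frac{ab}{l^2};\frac vl\Big).
\]
\end{lemma}

\begin{proof}
Detect the congruence by $v^{-1}\sum_{y\pmod v}e(y(dk+h)/v)$. Write $l=(y,v)$, $y=ly'$, and $v=lv'$. The sum over $k$ forces $l\mid b$ and $d\equiv-\overline{y'}b/l\pmod{v'}$. The sum over these $l$ values of $d$ forces $l\mid a$, and then equals $l\,e(-\overline{y'}(ab/l^2)/v')$. Now sum over $y'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:det}}
In a solution, a prime dividing $v$ and $u_2$ would divide $jd$, hence $d$, hence $h$. So $(v,u_2)=1$, and we may assume $(u_1,u_2)=1$.

Write $cv=h+dk$. For fixed $v$ we then sum over $dk\equiv-h\pmod v$ and $d\equiv-\bar jv\pmod{u_2}$, with the weight
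\[
\Phi_v(d,k)=\Phi\Big(\frac{h+dk}{Cv},\frac dR,\frac vV\Big).
\]
In the variables $d/R$, $k/M$, $v/V$, this has support of size $Y^{O(1)}$ and derivatives of order $i$ of size $Y^{O(i)}$. Poisson summation in $d$ modulo $vu_2$ and in $k$ modulo $v$ gives
\[
\mathcal S(u_1,u_2)=\sum_{\substack{u_1\mid v\\(v,u_2)=1}}\frac1{v^2u_2}\sum_{m_1,m_2\in\Z}\widehat\Phi_v\Big(\frac{m_1}{vu_2},\frac{m_2}v\Big)e\Big(-\frac{m_1\bar j}{u_2}\Big)\mathcal T(m_1\overline{u_2},m_2;v).
\]
We have $\widehat\Phi_v\lo x$. By integration by parts we may restrict to $m_1\lo Vu_2/R$ and $m_2\lo V/M$.

The term $m_1=m_2=0$ is the main term, with $\mathcal M(v)=v^{-2}\widehat\Phi_v(0,0)\mathcal T(0,0;v)$. This is $\lo C$ since $\mathcal T(0,0;v)\leq v\tau(v)$.

If exactly one frequency $m_i$ is non-zero, then $|\mathcal T|\leq\tau(v)(m_i,v)(h,v)$ by Lemma \ref{le:selberg}. As $(u_1,h)=1$, these terms contribute
\[
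\lo\frac x{V^2u_2}\cdot\frac V{u_1}\Big(\frac{Vu_2}R+\frac VM\Big)=\frac M{u_1}+\frac R{u_1u_2}\ll\frac V{u_1\sqrt{u_2}}.
\]

For $m_1m_2\neq0$ we apply Lemma \ref{le:selberg} and write $v=lv'$ and $m_i=lm_i'$, where $(l,u_2)=1$. With $s=u_1/(u_1,l)$, the contribution of a given $l$ is
\[
\frac x{Vu_2}\sum_{m_1',m_2'\neq0}e\Big(-\frac{lm_1'\bar j}{u_2}\Big)\sum_{\substack{s\mid v'\\(v',u_2)=1}}\frac{S(h\overline{u_2},-m_1'm_2';v')}{v'}\cdot\frac V{xlv'}\widehat\Phi_{lv'}\Big(\frac{m_1'}{v'u_2},\frac{m_2'}{v'}\Big).
\]
Fix the signs of $m_1',m_2'$ and split them smoothly into dyadic ranges, with $|m_1'm_2'|\asymp N\lo V^2u_2/(xl^2)$. The derivatives of order $i$ of the last factor, with respect to $\log|m_1'|$, $\log|m_2'|$, and $\log v'$, are $\ll_iY^{O(i+1)}$. So we may separate variables and merge $m_1',m_2'$ into $\ell=|m_1'm_2'|$, with coefficients $O(\tau(\ell))$.

We apply Lemma \ref{le:kloo} with $r=u_2$, $C_0=V/l$, and $X=V^2u_2/(l^2N)$, noting that $h\lo X$. The resulting bound increases with $N$. Evaluating it at $N=V^2u_2/(xl^2)$, where $X=x$, we get
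\[
\lo\frac{\sqrt x}l\Big(1+\frac{UJ}{u_1}\Big)^{1/2}\Big(1+\frac{(u_1,l)\sqrt x}{u_1u_2}\Big)^{1/2}\ll\frac{(u_1,l)^{1/2}}l\cdot\frac{x^{1/4}V}{u_1\sqrt{u_2}}.
\]
Here we used $u_1\ll UJ$ and $u_1u_2\ll\sqrt x$. Summing over $l\leq YV$ completes the proof. \qed

\section{Convolutions with a smooth factor}
We now deduce equidistribution for a triple convolution in which one variable is smooth.

\begin{proposition}\label{prop:smooth}
Let $2\leq z\leq J$ and suppose that $zUJ^{1/2}\leq x^{1/4}$. Let $\beta=\beta'\ast\gamma$, where $\beta'$ and $\gamma$ are bounded and supported on $z$-rough integers $c\asymp C$ and $u\asymp U$ coprime to $h$. Then for any $Y$-weight $\Psi$,
\[
\sum_d\bigg|\sum_r\beta(r)\bigg(\sum_{k:\ rk\equiv h\pmod d}\Psi\Big(\frac dR,\frac rR,\frac kM\Big)-\frac Md\int\Psi\Big(\frac dR,\frac rR,y\Big)\,dy\bigg)\bigg|\lo\frac x{\sqrt z}.
\]
\end{proposition}

\begin{proof}
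Separate variables and absorb $r^{it}$ into $\beta'$ and $\gamma$. We may then replace $\Psi$ by $\psi(k/M)$, with $d$ restricted to $[R/Y,RY]$.

If $(c,d)>1$, the congruence has no solutions, because $(c,h)=1$. By \eqref{eq:rough} the integrals for such pairs contribute $\lo x/z$. If $(c,d)=1$, then
\[
\frac Md\int\psi(y)\,dy-\frac1u\sum_{v\equiv h\bar c\pmod d}\psi\Big(\frac v{uM}\Big)\lo\frac1u,
\]
and these errors contribute $\lo CR=x/J\leq x/z$ in total. Define
\[
g(v):=\sum_u\gamma(u)\psi\Big(\frac v{uM}\Big)\Big(\1_{u\mid v}-\frac1u\Big)\lo1.
\]
It remains to bound $\sum_d\sum_{(c,d)=1}|\beta'(c)\sum_{v\equiv h\bar c\pmod d}g(v)|$.

Let $\omega\geq0$ be a $Y^{O(1)}$-weight majorising the ranges of $c/C$ and $d/R$. By Cauchy--Schwarz our sum is $\lo(CR\,\mathcal V)^{1/2}$, where
\[
\mathcal V=\sum_{c,d}\omega\Big(\frac cC,\frac dR\Big)\sum_{\substack{b\pmod d\\cb\equiv h}}\Big|\sum_{v\equiv b\pmod d}g(v)\Big|^2=\sum_{|j|\lo J}\mathcal V_j(g,g)
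\]
and
\[
\mathcal V_j(g_1,g_2):=\sum_{cv\equiv h\pmod d}\omega\Big(\frac cC,\frac dR\Big)g_1(v)\overline{g_2(v+jd)}.
\]
We dropped the condition $(c,d)=1$ by positivity. Since $CRJ=x$, it suffices to show that $\mathcal V\lo Jx/z$.

Suppose that $g_1,g_2\lo1$. Fix $c$ and one of $v$, $v+jd$, and apply the divisor bound to $d$. This gives
\begin{equation}\label{eq:trivial}
\mathcal V_j(g_1,g_2)\lo C\min(\|g_1\|_1,\|g_2\|_1)+R,
\end{equation}
where $R$ accounts for the case in which the two fixed numbers have product $h$. In particular $\mathcal V_0(g,g)\lo x\leq Jx/z$.

Now let $j\neq0$. By \eqref{eq:rough}, the terms of $g$ with $(u,j)>1$ have $\ell^1$-norm $\lo V/z$. By \eqref{eq:trivial} we can delete them from both copies of $g$ at a cost $\lo x/z$. What remains is
\[
\sum_{(uu',j)=1}\gamma(u)\overline{\gamma(u')}\Big(\mathcal S(u,u')-\frac{\mathcal S(u,1)}{u'}-\frac{\mathcal S(1,u')}u+\frac{\mathcal S(1,1)}{uu'}\Big).
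\]
For given $u,u'$, all four sums carry the same $Y^{O(1)}$-weight
\[
\omega\Big(\frac cC,\frac dR\Big)\psi\Big(\frac v{uM}\Big)\overline{\psi\Big(\frac{v+jd}{u'M}\Big)}.
\]
So the four main terms from Proposition \ref{prop:det} add up to
\[
-\frac1{u'}\sum_{(v,u')>1}\Big(\1_{u\mid v}-\frac1u\Big)\mathcal M(v).
\]
Summing over $u$ by the divisor bound and over $u'$ by \eqref{eq:rough}, these contribute $\lo CV/z=x/z$. The error terms contribute
\[
\lo U^2\cdot x^{1/4}VU^{-3/2}=x^{3/4}UJ^{1/2}\leq x/z.
\]
Thus $\mathcal V_j(g,g)\lo x/z$, as required.
\end{proof}

\section{Proof of Theorem \ref{thm:level}}

\subsection{Choice of the factorisation}
Let $T$ be an integer, sufficiently large in terms of $\eps$. Put
\[
\delta=(T^3+T^2+T)^{-1},\qquad z=x^{T\delta}.
\]
Take $T^2$ of the $\sigma_i$ equal to $T\delta$, and $T$ of them equal to $(T+1)\delta$. All primes involved then exceed $z$, and $x^{\sigma_i}\leq z^2$. Every integer in $[T^2,T^3]$ equals $iT+i'(T+1)$ with $0\leq i\leq T^2$ and $0\leq i'<T$. Hence every multiple of $\delta$ in $[1/4,3/4]$ is a subsum of the $\sigma_i$.

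The moduli $q\leq x^{1/2-\delta}$ are covered by \eqref{eq:bv} and \eqref{eq:rough}. So let $Q<q\leq2Q$ with $x^{1/2-\delta}\leq Q\leq x^{5/8-\eps}$. Choose a set of indices for which the product of the $x^{\sigma_i}$ is
\[
R=FQ,\qquad x^\delta\leq F\leq x^{2\delta}.
\]
Within it, choose a subset with product $U\in[zR^2/x,z^3R^2/x]$. In the notation \eqref{eq:param} we have $z\leq J\leq z^3$ and
\[
zUJ^{1/2}\leq z^6x^{1/4-2\eps+4\delta}\leq x^{1/4}.
\]

Let $\beta$ be the convolution of the chosen $\alpha_i$. Proposition \ref{prop:smooth} applies to $\beta$ with $h=fn$ for any $1\leq|f|\ll F$, and with $Y=F^{O(1)}$. Since the exponents are absolute and $T$ is large, the bound it provides satisfies
\begin{equation}\label{eq:saving}
F^{O(1)}x^{1+o(1)}z^{-1/2}\ll x.
\end{equation}

\subsection{Applying Cauchy--Schwarz}
Write $a_0a=mr$ with $r$ in the support of $\beta$ and $m\asymp M$. Put
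\[
\beta_0=\sum_r\beta(r),\qquad E(q,b)=\sum_{r\equiv b\pmod q}\beta(r)-\frac{\beta_0}{\varphi(q)}.
\]
The terms with $(m,q)>1$ occur only in the main term, and contribute $\ll x^{1+o(1)}/z$ by \eqref{eq:rough}. The rest contribute $\ll\sum_{q}\sum_m|E(q,n\overline m)|\ll(QM\mathcal D)^{1/2}$, where
\[
\mathcal D=\sum_{(q,W)=1}w\Big(\frac qQ\Big)\sums_{b\pmod q}|E(q,b)|^2\sum_{m:\ mb\equiv n\pmod q}w\Big(\frac mM\Big).
\]
Here $w\geq0$ is a fixed smooth majorant with compact support in $(0,\infty)$, and we dropped the condition $(q,n)=1$ by positivity.

Write the last sum as $M\widehat w(0)/q+\mathcal R(q,b)$. By \eqref{eq:bdh}, the first part contributes $\ll x^2(\log x)^{-A}$ to $QM\mathcal D$, for any $A$. The second part contributes $\mathcal E_1-2\operatorname{Re}\mathcal E_2+\mathcal E_3$ to $\mathcal D$, where
\begin{align*}
\mathcal E_1&=\sum_{(q,W)=1}w\Big(\frac qQ\Big)\sum_{\substack{r_1\equiv r_2\pmod q\\(r_1,q)=1}}\overline{\beta(r_1)}\beta(r_2)\mathcal R(q,r_1),\\
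\mathcal E_2&=\sum_{(q,W)=1}w\Big(\frac qQ\Big)\frac{\overline{\beta_0}}{\varphi(q)}\sum_{(r,q)=1}\beta(r)\mathcal R(q,r),\\
\mathcal E_3&=\sum_{(q,W)=1}w\Big(\frac qQ\Big)\frac{|\beta_0|^2}{\varphi(q)^2}\sums_{b\pmod q}\mathcal R(q,b).
\end{align*}
Since $QM=x/F$, it suffices to show that each $\mathcal E_i$ is $\ll x^{1+o(1)}$.

By Poisson summation and the bound for Ramanujan sums,
\[
\sums_{b\pmod q}\mathcal R(q,b)=\frac Mq\sum_{\ell\neq0}\widehat w\Big(\frac{\ell M}q\Big)S(\ell n,0;q)\ll\tau(q)(n,q).
\]
So $\mathcal E_3\ll x^{o(1)}RF\ll x$.

If $(r,q)>1$ and $\beta(r)\neq0$, then $mr\equiv n\pmod q$ has no solutions, so $\mathcal R(q,r)\ll M/Q$. By \eqref{eq:rough} we may therefore drop the conditions $(r_1,q)=1$ and $(r,q)=1$ at a cost $\ll x^{1+o(1)}F/z$. Then $\mathcal E_2\ll x$ follows from Proposition \ref{prop:smooth}, with $(d,k,h)=(q,m,n)$, and \eqref{eq:saving}.

\subsection{Switching the modulus}
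The terms of $\mathcal E_1$ with $r_1=r_2$ contribute $\ll x^{1+o(1)}$ by the divisor bound, since $mr_1\neq n$. In the other terms $r_2=r_1+fq$ with $1\leq|f|\ll F$, and $(f,r_1r_2)=1$ by roughness.

Write $mr_1=n+qk$. An integer $k$ arises in this way precisely when $qk\equiv-n\pmod{r_1}$, or equivalently $r_2k\equiv-fn\pmod{r_1}$. Hence
\[
w\Big(\frac qQ\Big)\mathcal R(q,r_1)=\sum_{k:\ r_2k\equiv-fn\pmod{r_1}}\Psi_f(r_1,r_2,k)-\frac1{r_1}\int\Psi_f(r_1,r_2,k)\,dk,
\]
where
\[
\Psi_f(r_1,r_2,k)=w\Big(\frac{r_2-r_1}{fQ}\Big)w\Big(\frac{fn+(r_2-r_1)k}{fr_1M}\Big).
\]
For $r_1,r_2\asymp R$ this is supported on $k\ll FM$. Its derivatives of order $i$ in $r_1/R$, $r_2/R$, $k/M$ are $\ll_iF^{O(i)}$.

We first remove the range $|k|\leq M/F$ with a smooth cut-off. Since $r_1$ divides $r_2k+fn\neq0$, this range contributes $\ll x^{o(1)}F\cdot R\cdot M/F=x^{1+o(1)}$ to the sums. The same bound holds for the integrals. For each sign of $k$ we are left with an $F^{O(1)}$-weight.

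Finally, the requirement that $(r_2-r_1)/f$ is an integer coprime to $W$ depends only on $r_1,r_2$ modulo $fW$. Write $r_2=cu$ and fix $f$ and the classes of $c,u$ modulo $fW$, in $O(F^3)$ ways. The requirement then involves $r_1$ alone, and disappears when we take absolute values over $r_1$. Proposition \ref{prop:smooth}, with $(d,r,h)=(r_1,r_2,\mp fn)$, and \eqref{eq:saving} now give $\mathcal E_1\ll x^{1+o(1)}$. \qed

\section{Reduction to a congruence class}
In this section we dispose of the class groups and of the small primes.

\begin{lemma}\label{le:class}
Let $L$ be a cubic field and $S$ a finite set of primes. There is a product $P_L$ of distinct primes outside $S$, all completely split in $L$, with the following property. Every non-zero multiple of $P_L$ which lies in $\mathcal N_{L,p}$ for all $p$ is an $L$-norm.
\end{lemma}

\begin{proof}
Call an ideal class \emph{available} if, for infinitely many completely split $\ell$, it contains $\mathfrak l'\mathfrak l^{-1}$ for some primes $\mathfrak l,\mathfrak l'$ above $\ell$. Let $H\subseteq\mathrm{Cl}(L)$ be the subgroup generated by the available classes. For each available class choose $|\mathrm{Cl}(L)|$ such primes $\ell\notin S$, all distinct. Let $P_L$ be their product.

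We claim that every character $\psi$ of $\mathrm{Cl}(L)/H$ factors through the norm on id\`eles. Let $G$ be the Galois group over $\Q$ of the normal closure of the Hilbert class field of $L$. Let $G_0\subseteq G_L\subseteq G$ be the subgroups fixing the normal closure of $L$ and $L$ itself. We view $\psi$ as a character of $G_L$.

By Chebotarev's theorem, every $g\in G_0$ is a Frobenius element of infinitely many completely split $\ell$. The values of $\psi$ at the primes above such an $\ell$ are the $\psi(\sigma g\sigma^{-1})$ with $\sigma\in G$. As $\psi$ is trivial on $H$, it follows that $\psi|_{G_0}$ is $G$-invariant. The group $G/G_0$ is $C_3$ or $S_3$, so $H^2(G/G_0,\mathbb C^\times)=0$, and $\psi|_{G_0}$ extends to a character $\chi$ of $G$. Multiplying $\chi$ by the sign character of $S_3$ if necessary, we get $\chi|_{G_L}=\psi$. By class field theory this means $\psi=\chi\circ\Nm_L$, as claimed.

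Now let $m$ be a multiple of $P_L$ as in the statement. Choose an id\`ele of $L$, integral at the finite places, with norm $m$ at every place of $\Q$. For $\ell\mid P_L$ take its components to be $m$ at $\mathfrak l$ and $1$ at the other two primes. Its ideal $\mathfrak b$ is integral, has norm $|m|$, and is divisible by all the chosen $\mathfrak l$.

For every $\psi$ as above, $\psi(\mathfrak b)=\chi(m)=1$. So the class of $\mathfrak b$ lies in $H$. Replacing suitable factors $\mathfrak l$ by $\mathfrak l'$ makes $\mathfrak b$ principal without changing its norm. Since $\Nm_L(-1)=-1$, it then has a generator of norm $m$.
\end{proof}

From now on $L$ is cubic, and $S$ consists of the primes up to $100$ and the primes ramified in $K$ or $L$. Fix $P_L$ as above. If $K$ is cubic, fix $P_K$ in the same way, coprime to $P_L$. Otherwise put $P_K=1$.

\begin{lemma}\label{le:local}
There is an integer $W$, divisible by $P_KP_L$ and by all $p\in S$, with the following property. For every admissible $n$ there is $a^\ast$ such that every integer $a\equiv a^\ast\pmod W$ satisfies $P_K\mid a$ and $P_L\mid n-a$, and, for all $p\mid W$,
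\[
a\in\mathcal N_{K,p},\qquad n-a\in\mathcal N_{L,p},\qquad \max(v_p(a),v_p(n-a))<v_p(W).
\]
\end{lemma}

\begin{proof}
For $p\in S$ let $\mathcal U_K=\mathcal N_{K,p}\setminus\{0\}$ and $\mathcal U_L=\mathcal N_{L,p}\setminus\{0\}$. These sets are open and accumulate at $0$, and $0=1+(-1)\in\mathcal U_K+\mathcal U_L$. Hence $\mathcal U_K+\mathcal U_L$ equals the compact set $\mathcal N_{K,p}+\mathcal N_{L,p}$.

For $p\mid P_L$ we have $\mathcal N_{L,p}=\Z_p$, and we take instead $\mathcal U_L=p\Z_p\setminus\{0\}$. As $p$ is unramified in $K$, the open set $\mathcal U_K$ meets every class modulo $p$. Hence $\mathcal U_K+\mathcal U_L=\Z_p$. The primes $p\mid P_K$ are treated symmetrically.

In each case let $\Omega_e$ be the set of $n\in\Z_p$ for which some $a$ satisfies $a+p^e\Z_p\subseteq\mathcal U_K$ and $n-a+p^e\Z_p\subseteq\mathcal U_L$. The $\Omega_e$ are open and increasing, and they cover $\mathcal U_K+\mathcal U_L$. By compactness a single $e=e_p$ suffices. Take $W=\prod p^{e_p}$.
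\end{proof}

We write $a_0=(a^\ast,W)$. Then $a^\ast/a_0$ is coprime to $W$, and $W/a_0$ has the same prime factors as $W$.

\section{Main theorem}

\begin{theorem}\label{thm:cyclic}
Let $K$ be any number field and let $L$ be a cyclic cubic field. Let $x$ be sufficiently large and let $n$ be admissible with $1\leq|n|\leq x$. Then there are $\gg x(\log x)^{-O(1)}$ positive $K$-norms $a\leq x/2$ for which $n-a$ is an $L$-norm.
\end{theorem}

\subsection{Constructing $K$-norms}
By Lemma \ref{le:local} and the Chinese remainder theorem, there is a non-zero totally positive $\xi_0\in\OO_K$ with $\Nm_K(\xi_0)\equiv a^\ast\pmod W$. Write $(\xi_0)=\mathfrak a_0\mathfrak a_1$, where $\mathfrak a_0$ is supported above $W$ and $\mathfrak a_1$ is coprime to $W$. Then $\mathfrak a_0$ has norm $a_0$. Let $\mathcal C_1$ be the narrow ray class of $\mathfrak a_1$ modulo $W$, and let $\mathcal C_i$ be the trivial class for $i\geq2$.

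Take $\sigma_1,\dots,\sigma_t$ from Theorem \ref{thm:level} with $\eps=1/200$, and put $x_1=x/(2^{t+1}W)$. For $p\in(x_1^{\sigma_i},2x_1^{\sigma_i}]$ with $p\nmid n$, let $\alpha_i(p)$ be the number of prime ideals of norm $p$ in $\mathcal C_i$.

Let $\chi$ be non-principal with modulus coprime to $W$. Then $\chi\circ\Nm_K$ is ramified at a prime outside $W$, so it is not a ray class character modulo $W$. The Siegel--Walfisz theorem for number fields \cite{Goldstein} therefore shows that each $\alpha_i$ is Siegel--Walfisz away from $W$. It also gives
\[
X:=\sum_a\alpha(a)\asymp x(\log x)^{-t}.
\]

For $\mathfrak p_i\in\mathcal C_i$, the ideal $\mathfrak a_0\mathfrak p_1\cdots\mathfrak p_t$ has a totally positive generator congruent to $\xi_0$ modulo $W$. So if $\alpha(a)\neq0$, then $a_0a\leq x/2$ is a $K$-norm congruent to $a^\ast$ modulo $W$.

\subsection{Sifting the inert primes}
Let $\mathcal A$ consist of the numbers $m=n-a_0a$, with multiplicity $\alpha(a)\ll1$. They are non-zero, as $a>1$ and $(a,n)=1$. Let $\mathcal P$ be the set of primes $p\nmid nW$ inert in $L$. The inert primes have density $2/3$, so $\mathcal P$ satisfies the hypothesis of Lemma \ref{le:sieve}, uniformly in $n$.

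Take $y=2\sqrt x$. Then $y^{1.23}\leq x_1^{0.62}$, and $0.62=5/8-1/200$. So Theorem \ref{thm:level} bounds the remainder, and $\gg X(\log x)^{-2/3}$ elements $m$ are coprime to $P(y)$.

Consider such an $m$. It is not divisible by any prime $p\mid n$ with $p\nmid W$. Since $|m|<y^2$, it has at most one inert prime factor $p_0\nmid W$, counted with multiplicity. At every other prime $m\in\mathcal N_{L,p}$: for $p\mid W$ this holds by Lemma \ref{le:local}, and otherwise $p$ splits or $m$ is a unit. Also $m$ is a norm at infinity.

If $p_0$ exists, the reciprocity law for the cyclic extension $L/\Q$ makes $m$ a local norm at $p_0$ as well. This is impossible, as $p_0$ is inert and $v_{p_0}(m)=1$. Hence $m\in\mathcal N_{L,p}$ for all $p$. Since $P_L\mid m$, Lemma \ref{le:class} shows that $m$ is an $L$-norm. \qed

\section{A variant for non-Galois cubic fields}
For a non-Galois cubic field the inert primes have density only $1/3$, but there is no reciprocity law to exclude a single large one. We therefore treat the two summands symmetrically.

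\begin{theorem}\label{thm:nongalois}
The conclusion of Theorem \ref{thm:cyclic} also holds if $K$ and $L$ are non-Galois cubic fields.
\end{theorem}

One of $(x/10,x/5]$ and $(2x/5,x/2]$ has distance at least $x/10$ from $n$. Call it $I$. Let $n'$ be the largest divisor of $n$ coprime to $W$, and put
\[
\mathcal I=\{a\in I:a\equiv a^\ast\pmod W,\ (a,n')=1\},\qquad X=\frac{|I|\varphi(n')}{Wn'}.
\]
Let $\mathcal P_K$ be the set of primes $p\nmid nW$ inert in $K$. Let $G_K$ be the indicator function of the integers with no prime factor in $\mathcal P_K$. Put
\[
\mathfrak c_K=\prod_p\Big(1-\frac{\1_{p\in\mathcal P_K}}p\Big)\Big(1-\frac1p\Big)^{-1/3},\qquad\varrho_K=\frac{\mathfrak c_K}{\Gamma(2/3)(\log x)^{1/3}}.
\]
We use the same notation for $L$.

An unramified prime which is not inert has a factor of degree one. So by Lemmas \ref{le:class} and \ref{le:local}, it suffices to bound $\sum_{a\in\mathcal I}G_K(a)G_L(n-a)$ from below.

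\begin{lemma}\label{le:minorant}
There is a function $0\leq G_K^-\leq G_K$, supported on $\mathcal I$, such that $\sum_aG_K^-(a)\geq0.999\,\varrho_KX$ and, for every $A$,
\[
\sum_{\substack{q\leq x^{0.48}\\(q,nW)=1}}\tau_3(q)\bigg|\sum_{a\equiv n\pmod q}G_K^-(a)-\frac1{\varphi(q)}\sum_{(a,q)=1}G_K^-(a)\bigg|\ll\frac x{(\log x)^A}.
\]
The same holds for $L$, with $n-\mathcal I$ in place of $\mathcal I$.
\end{lemma}

\begin{proof}
The two cases are alike, since $n-a$ has constant sign and size $\asymp x$ on $I$. Let $G(m)=G_K(m)\1_{(m,nW)=1}$ and $W'=W/a_0$. We claim that, for fixed $\delta>0$, for $x^\delta\leq y\leq2x$, and for $(b,W)=1$,
\begin{equation}\label{eq:lsd}
\sum_{\substack{m\leq y\\m\equiv b\pmod{W'}}}G(m)=(1+o(1))\frac{\varphi(n')}{W'n'}\cdot\frac{\mathfrak c_K\,y}{\Gamma(2/3)(\log y)^{1/3}}.
\end{equation}

First let $n'=1$, and let $\chi$ be a character modulo $W'$. By Chebotarev's theorem, the mean of $G\chi$ over the primes is $2/3$ if $\chi$ is principal. It is $-1/3$ if $\chi$ is induced by the character of the quadratic resolvent of $K$, and it is $0$ otherwise. The Landau--Selberg--Delange method \cite[Theorem 13.2]{Kou} then gives \eqref{eq:lsd} with error $O(y/\log y)$.

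In general, detect $(m,n')=1$ by M\"obius inversion over $d\mid n'$, using complete multiplicativity. The terms with $d>\sqrt y$ are negligible, and $\sum_{d\mid n'}(\log2d)/d\ll(\log\log x)^2$. This proves \eqref{eq:lsd} uniformly in $n$.

Write $a\in\mathcal I$ as $a_0a'$. By \eqref{eq:lsd}, the sum over $\mathcal I$ of
\[
G(a')\frac{\log a'}{\log2x}=\sum_{mp^i=a'}G(m)G(p)\frac{\log p}{\log2x}
\]
is $(1+o(1))\varrho_KX$. We define $G_K^-(a)$ by discarding some of these terms.

We discard the terms with $i\geq2$, which contribute $O(x/\log x)$. We also discard those with $\min(m,p)\leq x^\delta$, which contribute
\[
\ll\frac x{\log x}\bigg(\sum_{m\leq x^\delta}+\sum_{x^{1-\delta}\ll m\leq2x}\bigg)\frac{G(m)}m\ll\delta^{2/3}\varrho_KX.
\]
Here we bounded the first sum by an Euler product and the second by \eqref{eq:lsd}. Finally, split $m$ and $p$ into classes modulo $W$ and into intervals of ratio $1+(\log x)^{-2}$. Discard the boxes on which $a_0mp$ does not stay in $I$, at a cost $O(x/\log^2x)$.

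For small fixed $\delta$ the required lower bound follows. On each remaining box the sequence in $p$ is Siegel--Walfisz away from $W$, since it is defined by splitting conditions in a field unramified outside $W$. So \eqref{eq:bv} applies. The factor $\tau_3(q)$ is inserted by Cauchy--Schwarz and the trivial bound $O(x/\varphi(q))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nongalois}]
Let
\[
\nu_K(a)=\Big(\sum_{d\mid a}\lambda_d\Big)^2=\sum_{q\mid a}\mu_K(q)
\]
be Selberg's majorant for $G_K$ with density $1/\varphi$. Thus $\lambda_1=1$, the $\lambda_d$ are supported on square-free $d\leq x^{0.24}$ composed of primes in $\mathcal P_K$, and they minimise $\sum_q\mu_K(q)/\varphi(q)$. By \cite[Section 7.1]{FI} we have $|\mu_K|\leq\tau_3$, and the minimum is $1/H_K$, where
\[
H_K=\sum_{\substack{d\leq x^{0.24}\\p\mid d\Rightarrow p\in\mathcal P_K}}\mu(d)^2\prod_{p\mid d}\frac1{p-2}\geq\sum_{\substack{d\leq x^{0.24}\\p\mid d\Rightarrow p\in\mathcal P_K}}\frac1d\geq(1+o(1))\frac{(0.24\log x)^{1/3}}{\mathfrak c_K\Gamma(4/3)}.
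\]
For $n'=1$ the last step is again the Landau--Selberg--Delange method. Omitting an inert prime $p\mid n'$ multiplies the sum by at least $1-1/p$, which matches the change in $1/\mathfrak c_K$. Since $\Gamma(2/3)\Gamma(4/3)=2\pi/(3\sqrt3)$, we get
\begin{equation}\label{eq:half}
\varrho_KH_K\geq\frac{3\sqrt3}{2\pi}(0.24)^{1/3}+o(1)>0.513,
\end{equation}
and likewise for $L$.

Expanding $(\nu_K(a)-G_K(a))(\nu_L(b)-G_L(b))\geq0$ gives
\begin{equation}\label{eq:vector}
G_K(a)G_L(b)\geq G_K^-(a)\nu_L(b)+\nu_K(a)G_L^-(b)-\nu_K(a)\nu_L(b).
\end{equation}
We sum this over $a\in\mathcal I$ with $b=n-a$. By Lemma \ref{le:minorant}, the first term gives
\[
\sum_aG_K^-(a)\sum_{(q,a)=1}\frac{\mu_L(q)}{\varphi(q)}+O\Big(\frac x{(\log x)^A}\Big).
\]
The inner sum is Selberg's quadratic form at the coefficients $\lambda_d\1_{(d,a)=1}$, so it is at least the minimum $1/H_L$. By \eqref{eq:half} the main term is thus at least $0.51X/(H_KH_L)$. The second term in \eqref{eq:vector} is symmetric.

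For the last term, counting in progressions gives
\[
\sum_{a\in\mathcal I}\nu_K(a)\nu_L(n-a)=X\sum_{(q_1,q_2)=1}\frac{\mu_K(q_1)\mu_L(q_2)}{q_1q_2}+O(x^{0.97}).
\]
The double sum is the expectation of $\nu_K(a)\nu_L(b)$ in the following model. Independently for each $p\leq x^{0.24}$ with $p\nmid nW$, the events $p\mid a$ and $p\mid b$ are disjoint and each has probability $1/p$.

Compare this with the model in which the two events are independent and each has probability $1/(p-1)$. There the expectation is $1/(H_KH_L)$. At each prime, the three possible outcomes of the first model have exactly $(p-1)^2/(p(p-2))$ times their probability in the second. Since $\nu_K\nu_L\geq0$, the double sum is at most
\[
\frac1{H_KH_L}\prod_{m\geq101}\frac{(m-1)^2}{m(m-2)}=\frac{100}{99H_KH_L}.
\]
As $H_K,H_L\ll\log x$, we conclude that
\[
\sum_{a\in\mathcal I}G_K(a)G_L(n-a)\geq\Big(1.02-\frac{100}{99}\Big)\frac X{H_KH_L}-O\Big(\frac x{(\log x)^A}\Big)\gg\frac x{(\log x)^3}.\qedhere
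\]
\end{proof}

\end{document}
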